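\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Cut}{\textsc{Cut}}

\title{Min-Max Directed Cuts: Polylogarithmic Approximation for Any Number of Objectives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Min-Max Directed Cuts}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
A min-max cut problem asks for one cut that is cheap under each of $K$ cost functions. The functions may describe the vertices of a network, groups of users, or possible scenarios. Even for $s$-$t$ cut, the known approximation ratios are polynomial, while the known hardness is only $\log^{1-\epsilon}K$.

We give a randomized polynomial time $\log^{O(1)}n\cdot\log K$ approximation for min-max $s$-$t$ cut in \emph{directed} graphs. Since regret is a directed cut in a residual network, the same ratio holds for min-max regret $s$-$t$ cut. We then obtain such a ratio for min-max symmetric directed multicut, which contains feedback arc set and 2CNF deletion. This leads to a classification: under a standard complexity assumption, a Boolean minimum constraint satisfaction problem has a polylogarithmic approximation with $K$ objectives exactly when it has one with a single objective.
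\end{abstract}

\section{Introduction}

Correlation clustering \cite{BBC} asks for a partition of a signed graph with few disagreements, and on general graphs it is equivalent to multicut \cite{DEFI}. A solution of low total cost may place all of that cost on one part of the graph, and min-max objectives are meant to prevent this. Ahmadi, Galhotra, Khuller, Saha and Schwartz \cite{AGKSS} minimized the largest cost of a cluster. They reduced this problem to a min-max form of multicut and obtained a logarithmic ratio, which Kalhan, Makarychev and Zhou \cite{KMZ} improved to $2+\epsilon$. Puleo and Milenkovic \cite{PM} minimized the largest cost of a vertex. For that objective Charikar, Gupta and Schwartz \cite{CGS} gave an $O(\sqrt n)$-approximation on general graphs, and they proposed min-max graph cuts as a family for further study. Ahmadi et al.\ point to the distance between this bound and the $O(\log n)$ ratio for total cost as a sign that local objectives are harder.

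The vertex objective is an instance of a standard model of robust optimization. There are $K$ nonnegative cost functions, called \emph{scenarios}, and we minimize either the largest cost or the largest \emph{regret}, the excess over the scenario's own optimum. Both versions of $s$-$t$ cut are strongly NP-hard already for a constant number of scenarios \cite{ABV08}. Averaging the scenarios gives ratio $K$ \cite{ABV09}. Kasperski and Zieli\'nski \cite{KZ} ruled out ratio $\log^{1-\epsilon}K$ for both versions unless NP has quasi-polynomial time algorithms. We know of no published ratio for either version on general graphs that is subpolynomial in $n$ and $K$.

More is known for problems that can be solved by dynamic programming. Li, Xu and Zhang \cite{LXZ} gave an $O(\log n\log K)$-approximation for min-max shortest path in quasi-polynomial time. Bamas, Li and Rohwedder \cite{BLR} extended this to a general class of dynamic programs, and also obtained ratio $O(n^\epsilon)$ in polynomial time. Taziki and Vakilian \cite{TV} recently studied min-max network design. Minimum cut in a general graph has no comparable dynamic program.

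In this paper we show that many objectives cost only a polylogarithmic factor for cut problems, in polynomial time and in directed graphs. Directions matter even if the input is undirected, because the regret of an undirected cut is a directed cut function.

\section{Results \& High Level Ideas}

Throughout, $G=(V,E)$ is a directed graph on $n$ vertices with cost functions $c_1,\dots,c_K:E\to\mathbb{Q}_{\ge0}$, where $K\ge2$. We write $\delta(S)$ for the set of arcs leaving $S$. All algorithms are randomized, run in time polynomial in the input size, and succeed with probability at least $2/3$.

\begin{definition}[Min-max Directed Cut]
Given $s,t\in V$, find $S\subseteq V$ with $s\in S$ and $t\notin S$ that minimizes $\max_i c_i(\delta(S))$. In the regret version, minimize $\max_i\big(c_i(\delta(S))-\mathrm{opt}_i\big)$, where $\mathrm{opt}_i$ is the minimum cost of an $s$-$t$ cut under $c_i$.
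\end{definition}

\begin{theorem}\label{thm:cut}
Min-max directed cut and its regret version have $O(\log^{29}n\cdot\log K)$-approximation algorithms.
\end{theorem}

By the lower bound of \cite{KZ}, the approximability of both problems is thus polylogarithmic. The next problem was studied with one objective by Klein, Plotkin, Rao and Tardos \cite{KPRT}.

\begin{definition}[Min-max Symmetric Multicut]
Given demand pairs $\{u,v\}$ of distinct vertices, find $Z\subseteq E$ such that no demand pair lies in one strongly connected component of $G-Z$ and $\max_i c_i(Z)$ is minimized.
\end{definition}

\begin{theorem}\label{thm:multi}
Min-max symmetric multicut has an $O(\log^{30}n\cdot\log K)$-approximation algorithm. So do the $K$-scenario min-max versions of feedback arc set, 2CNF deletion, undirected multicut and correlation clustering.
\end{theorem}

Taking one scenario per vertex gives the vertex-wise objectives. For example, we can order the vertices of a digraph so that the largest number of backward arcs at a vertex is within a polylogarithmic factor of optimal. For the undirected special case of correlation clustering, the published ratios are $O(\sqrt n)$ for the vertex objective \cite{CGS} and $O(K\log n)$ for general scenarios \cite{MABT}.

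\begin{definition}[Min-max CSP]
Fix a finite set $\Gamma$ of nonempty Boolean relations. An instance has $n$ variables and a list of constraints from $\Gamma$, each with a cost in every scenario. Find an assignment that minimizes the largest total cost of violated constraints in a scenario.
\end{definition}

The set $\Gamma$ is \emph{$0$-valid} (\emph{$1$-valid}) if the all-zero (all-one) tuple lies in every relation. It is \emph{bijunctive} if every relation is a conjunction of clauses with at most two literals. It is \emph{IHS-B} if, possibly after exchanging $0$ and $1$ in all relations, every relation is a conjunction of clauses of the forms $x_1\vee\dots\vee x_p$, $\neg x\vee y$ and $\neg x$.

\begin{theorem}\label{thm:csp}
If $\Gamma$ is $0$-valid, $1$-valid, bijunctive or IHS-B, then min-max CSP has an $O_\Gamma(\log^{30}n\cdot\log K)$-approximation algorithm. For every other $\Gamma$ there is no polylogarithmic approximation, even with one scenario, unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(n^{\operatorname{polylog}n})$.
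\end{theorem}

The negative half of Theorem~\ref{thm:csp} is due to Khanna, Sudan, Trevisan and Williamson \cite{KSTW}. Our contribution is that all of their remaining cases tolerate many objectives. We have not optimized the exponents in the ratios or the degree of the running time, and both are large.

\subsection{High Level Ideas}

The usual relaxation gives each vertex a value $g(x)$, the probability that $x\in S$. Cutting at a random threshold is cheap in expectation for each scenario. But one random number decides the whole cut, and every threshold may be expensive for some scenario. We need to replace it by many independent decisions, each of bounded effect.

Let $q(x,y)$ be the probability that $x\in S$ and $y\notin S$. For a \emph{landmark} $a$, the function $g(a)-(1+\eps)q(a,x)$ is at most $g(x)$, and is close to $g(x)$ when $a$ is close to $x$. So $g$ is approximately a maximum of such functions, as in McShane's extension formula \cite{McShane}. To cut a maximum at a threshold, it is enough to cut each of its terms where that term is nearly the largest. These subproblems can be solved independently.

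The function $q(a,\cdot)$ is itself a fractional cut, obtained by conditioning on $a\in S$ and exchanging the two sides. We can therefore recurse on the reversed graph. The next step conditions on $a'\notin S$ for a nearby landmark $a'$. The event that $a\in S$ and $a'\notin S$ is rare, and the relaxation requires every budget to hold conditionally on it. This bounds the effect of each subproblem. Each step keeps the direction of the cut and loses a factor of only $1+O(\eps)$ in expectation.

The recursion has nearly logarithmic depth, so listing all sequences of landmarks would take quasi-polynomial time. Instead we create only the subproblems that the current fractional solution needs, and solve again. Two devices keep their number polynomial. Landmarks are averages over sets, chosen so that a subproblem with many siblings has few vertices. In addition, we maximize a logarithmic potential, which limits how often distances can change.

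Several ingredients come from earlier work. Conditioning is the idea behind lift-and-project relaxations \cite{LS}. Conditional budgets on a tree, analyzed by exponential moments, are used in \cite{LXZ,BLR}. Exponential shifts are from \cite{MPX,MPVX}. Doubly exponential density classes go back to Seymour \cite{Seymour}. Counting changes over dyadic time intervals is the Rademacher--Menshov argument, used similarly in interior point methods \cite{LV}.

\section{Min-Max Directed Cut}

We first normalize the costs. Let $\alpha$ be the ratio we aim for and $c_{\min}$ the least positive cost. Try every power of two between $c_{\min}/(4\alpha)$ and twice the sum of all costs, divide the costs by it, and keep the best solution found. It then suffices to find a solution of cost at most $\alpha$, assuming that one of cost at most $1$ exists. If the optimum is zero, the smallest guess yields cost below $c_{\min}$, hence zero. The same normalization is used in Sections~\ref{sec:multi} and~\ref{sec:csp}.

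Let $\lambda=\max\{\lambda_0,\lceil\log_2 n\rceil\}$, where $\lambda_0$ is a sufficiently large absolute constant. Set
\[
\eps=\frac1\lambda,\qquad M=\lambda^6,\qquad h=\Big\lceil\frac{\lambda}{2\log_2\lambda}\Big\rceil,\qquad w_k=M^{-k-1}\quad(k\ge-2).
\]
Then $8^\lambda\le M^h=2^{O(\lambda)}$ and $(1+10\eps)^h\le2$.

A function evaluated at a distribution on $V$ means its expectation, with independent samples for different arguments. A nonempty set stands for the uniform distribution on it. As usual, we assume exact sampling from uniform and exponential distributions.

\subsection{LP Relaxation}

The relaxation is indexed by a rooted forest of depth at most $h$. Every node other than a root is labeled by a distribution on $V$. The \emph{$\nu$-arcs} of a node $\nu$ are the arcs of $G$ if $\nu$ has even depth, and their reversals if it has odd depth. Reversal keeps the costs.

Node $\nu$ has nonnegative variables $z_\nu$, $g_\nu(x)$ and $q_\nu(x,y)$. Write $d_\nu(x,y)=q_\nu(x,y)+q_\nu(y,x)$. For all $x,y,u\in V$ and $i\in[K]$ we require
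\begin{align}
&q_\nu(x,x)=0,\qquad q_\nu(x,y)\le q_\nu(x,u)+q_\nu(u,y),\label{eq:tri}\\
&q_\nu(x,y)-q_\nu(y,x)=g_\nu(x)-g_\nu(y),\label{eq:pot}\\
&g_\nu(x)\le z_\nu,\qquad d_\nu(x,y)\le z_\nu,\qquad z_\nu\le1,\label{eq:mass}\\
&\textstyle\sum_{\nu\text{-arcs }e}c_i(e)\,q_\nu(e)\le z_\nu.\label{eq:budget}
\end{align}
Roots have $z_\nu=1$. If $\mu$ is a child of $\nu$ with label $\pi$, we require
\begin{equation}\label{eq:child}
z_\mu=g_\nu(\pi),\qquad g_\mu(x)=q_\nu(\pi,x),\qquad q_\mu(x,y)\le q_\nu(y,x).
\end{equation}
Note that $d_\nu$ is a semimetric.

We also allow a \emph{side system}: polynomially many linear constraints on the variables of the roots and on auxiliary variables. It is \emph{realizable} if it has a solution in which every root $\nu$ has
\[
g_\nu(x)=\mathbf 1[x\in S_\nu],\qquad q_\nu(x,y)=\mathbf 1[x\in S_\nu,\ y\notin S_\nu]
\]
for some set $S_\nu$ with $\max_i c_i(\delta(S_\nu))\le1$.

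\begin{lemma}\label{lem:valid}
If the side system is realizable, the LP is feasible for every forest with the given roots.
\end{lemma}
\begin{proof}
For a child $\mu$ of $\nu$ with label $\pi$, put $S_\mu=V\setminus S_\nu$ and $z_\mu=z_\nu\,\pi(S_\nu)$. At every node put $g_\nu(x)=z_\nu\mathbf 1[x\in S_\nu]$ and $q_\nu(x,y)=z_\nu\mathbf 1[x\in S_\nu,y\notin S_\nu]$. Constraints (\ref{eq:tri})--(\ref{eq:mass}) are immediate. Complementing a set and reversing the arcs preserves its cost, which gives (\ref{eq:budget}). Finally, $q_\nu(\pi,x)=z_\nu\pi(S_\nu)\mathbf 1[x\notin S_\nu]=g_\mu(x)$, and $z_\mu\le z_\nu$. This gives (\ref{eq:child}). \qed
\end{proof}

We now specify which children the rounding needs. Let
\[
\kappa=2^{11},\qquad J=\lceil\log_\kappa\lambda\rceil,\qquad N_0=M^3,\qquad N_j=N_{j-1}^{\kappa}.
\]
The indices $j=0,\dots,J$ are called \emph{levels}. Observe that $N_J\ge n$.

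Each node $\nu$ has a set $U_\nu\subseteq V$ of \emph{members} and a real \emph{capacity} $n_\nu\in[1,n]$. Roots have $U_\nu=V$ and $n_\nu=n$. For a node of depth $k<h$, define
\[
m_j=n_\nu/N_j,\qquad r_j=\kappa^{J-j}\lambda^3w_{k+1}.
\]
A member $x$ is \emph{$j$-dense} if at least $m_j$ members lie within $d_\nu$-distance $r_j$ of $x$. Every member is $J$-dense. The \emph{rank} of $x$ is the least $j$ for which it is $j$-dense.

For each level $j$, the node has a family of at most $n$ nonempty subsets of $V$, its \emph{landmarks} of level $j$. Landmarks of different levels are treated as different objects. A \emph{user} of a landmark $C$ of level $j$ is a member $x$ of rank at least $j$ with $d_\nu(x,C)\le100r_j$. For landmarks $A$ and $C$, define the distribution
\[
\pi_{AC}=\frac{(1-\eps^2)A+2\eps C}{L},\qquad\text{where } L=1+2\eps-\eps^2 .
\]

\begin{definition}\label{def:closed}
A forest with members, capacities, landmarks and a feasible LP solution is \emph{closed} if every node $\nu$ of depth $k<h$ satisfies the following.
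\begin{enumerate}
\item[(a)] If $z_\nu\le2w_{k-2}$, then every $j$-dense member $x$ has a landmark $A$ of level $j$ with $d_\nu(x,A)\le50r_j$.
\item[(b)] If $\lev(A)\le\lev(C)$ and $C$ has a user, then $\nu$ has a child $\mu_{AC}$ with label $\pi_{AC}$ whose members include all users of $C$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:closed}
Given at most $2n$ roots and a side system, a deterministic polynomial time algorithm finds either a closed forest or a forest whose LP is infeasible.
\end{theorem}

By Lemma~\ref{lem:valid}, the first outcome occurs whenever the side system is realizable. We prove Theorem~\ref{thm:closed} in Section~\ref{sec:grow}. Until then, fix a closed forest.

\subsection{Approximation Algorithm}

A call $\Cut(\nu,\tau,X)$ takes a node $\nu$ of depth $k$, a real threshold $\tau$ and a nonempty set $X$. The call is \emph{valid} if
\begin{equation}\label{eq:inv}
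X\subseteq U_\nu,\qquad g_\nu(x)\le w_{k-1}\ \text{ for all }x\in X,\qquad z_\nu\le2w_{k-2}.
\end{equation}
Every call at a root is valid. When describing one call, we drop the subscript $\nu$ and write $w=w_k$ and $w'=w_{k+1}$.

Each landmark $A$ receives two independent exponential \emph{shifts} $\xi_A$ and $\zeta_A$ of mean $3\lambda^2w'$. With $\sigma=200r_0$, define two scores:
\begin{align*}
\varphi_A(x)&=q(x,A)+\eps\,q(A,x)+\sigma\lev(A)-\xi_A,\\
\psi_C(x)&=d(x,C)-100r_{\lev(C)}-\zeta_C .
\end{align*}
Let $\varphi(x)$ and $\psi(x)$ be their minima over all landmarks. A landmark is \emph{near-best} for a score at $x$ if it is within $3\lambda w'$ of the minimum. The shifts are \emph{good} if none exceeds $6r_J$ and every $x\in X$ has at most $\lambda$ near-best landmarks for each score.

Given an offset $\theta$, put
\[
f_{AC}(x)=g(x)-\tau-\theta-(1-\eps)\varphi_A(x)-\eps\,\psi_C(x),\qquad F(x)=\max_{A,C}f_{AC}(x).
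\]
By (\ref{eq:pot}), $g(x)-q(x,A)=g(A)-q(A,x)$ and $g(x)-d(x,C)=g(C)-2q(C,x)$. Hence there is a number $\tau_{AC}$, independent of $x$, such that
\begin{equation}\label{eq:linear}
f_{AC}(x)=L\big(\tau_{AC}-q(\pi_{AC},x)\big).
\end{equation}

\medskip\noindent\textbf{Algorithm 1: $\Cut(\nu,\tau,X)$}
\begin{enumerate}
\item If $\nu$ has depth $h$, report failure and return.
\item Delete every $\nu$-arc $(x,y)$ with $x,y\in X$ and $q(x,y)>\eps w'$.
\item Draw the shifts, and redraw all of them until they are good.
\item Draw $\theta$ uniformly from $[-(1-\eps)w,(1-\eps)w]$.
\item For each pair of landmarks let
\[
X_{AC}=\{x\in X:\ F(x)\le(1+\eps)Lw',\ \ f_{AC}(x)\ge-(1+\eps)Lw'\}.
\]
If $X_{AC}\ne\emptyset$, call $\Cut(\mu_{AC},\tau_{AC},X_{AC})$ with fresh randomness.
\end{enumerate}
Deleting a reversed arc means deleting the original arc of $G$.

\subsection{Analysis}

If $x\in X_{AC}$, then $|f_{AC}(x)|\le(1+\eps)Lw'$ and
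\[
(1-\eps)\big(\varphi_A(x)-\varphi(x)\big)+\eps\big(\psi_C(x)-\psi(x)\big)=F(x)-f_{AC}(x)\le3w'.
\]
So $A$ is near-best for $\varphi$ at $x$, and $C$ is near-best for $\psi$ at $x$.

\begin{lemma}\label{lem:count}
The shifts are good with probability at least $1-\eps$. Each $x\in X$ lies in at most $\lambda^2$ sets $X_{AC}$, and in at most $(1+8\eps)/M$ of them in expectation.
\end{lemma}
\begin{proof}
We use the argument of \cite{MPVX}. Fix $x$ and one score, for a single draw of the shifts. Condition on the $(p+1)$st smallest value of the score and on which $p$ landmarks lie below it. By memorylessness, each of these $p$ lies more than $3\lambda w'$ below it with probability at least $e^{-\eps}$, independently. Thus more than $p$ landmarks are near-best with probability at most $(1-e^{-\eps})^p\le\eps^p$. Summing the first bound over $p\ge0$ shows that their expected number is at most $e^\eps$.

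A shift exceeds $6r_J$ with probability $e^{-2\lambda}$. So the shifts fail to be good with probability at most $2(J+1)ne^{-2\lambda}+2n\eps^\lambda\le\eps$. The bound $\lambda^2$ follows from goodness.

The two scores are independent. After conditioning on goodness, the expected number of near-best pairs at $x$ is at most $e^{2\eps}/(1-\eps)$. For each such pair, the probability over $\theta$ that $|f_{AC}(x)|\le(1+\eps)Lw'$ is at most $(1+\eps)L/((1-\eps)M)$. The product is at most $(1+8\eps)/M$. \qed
\end{proof}

\begin{lemma}\label{lem:children}
In a valid call of depth less than $h$, we have $|\varphi(x)|,|\psi(x)|\le\eps w/2$ for all $x\in X$. If $X_{AC}\neq\emptyset$, then $\mu_{AC}$ exists and the call made to it is valid.
\end{lemma}
\begin{proof}
Let $x\in X$ have rank $j^*$. Let $A$ and $C$ be near-best at $x$ for $\varphi$ and $\psi$, and let $j=\lev(C)$. Property (a) gives $\psi(x)\le-50r_{j^*}$. Since $3\lambda w'\le r_J$ and the shifts are good,
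\[
0\le d(x,C)\le100r_j+7r_J-50r_{j^*}.
\]
Thus $d(x,C)\le100r_j$ and $50r_{j^*}\le107r_j$. The radii decrease by a factor $\kappa$ per level, so $j\le j^*$. Hence $x$ is a user of $C$.

Next, $\varphi(x)\le\varphi_C(x)\le100r_0+\sigma j$. Since $A$ is near-best,
\[
\eps\,q(A,x)+\sigma\lev(A)\le107r_0+\sigma j .
\]
In particular $\lev(A)\le j$. Put $R=\sigma(J+1)$. As $r_0\le\kappa\lambda^4w'$, we have $R\le\lambda^5w'/2=\eps w/2$. The bounds above, together with $\varphi(x)\ge-6r_J$ and $\psi(x)\ge-106r_0$, give $|\varphi(x)|,|\psi(x)|\le R$. They also give $q(A,x),q(C,x)\le\lambda R\le w$.

Now let $x\in X_{AC}$. By property (b), $\mu=\mu_{AC}$ exists and $x\in U_\mu$. By (\ref{eq:child}), $g_\mu(x)=q(\pi_{AC},x)\le w_k$. By (\ref{eq:child}) and (\ref{eq:pot}),
\[
z_\mu=g(\pi_{AC})\le g(x)+q(\pi_{AC},x)\le w_{k-1}+w_k\le2w_{k-1}.
\]
This is (\ref{eq:inv}) at depth $k+1$. \qed
\end{proof}

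In a run from a root, each vertex lies in at most $\lambda^{2k}$ calls of depth $k$. Since $\lambda^{2h}=2^{O(\lambda)}$, the run takes expected polynomial time.

\begin{lemma}\label{lem:sep}
After a valid call in whose recursion no failure is reported, no path of undeleted $\nu$-arcs inside $X$ leads from a vertex with $g\ge\tau+w$ to a vertex with $g\le\tau-w$.
\end{lemma}
\begin{proof}
We use downward induction on the depth. At depth $h$ the statement is vacuous. Suppose such a path exists. By Lemma~\ref{lem:children}, on $X$ we have
\[
|F-(g-\tau)|\le(1-\eps)w+\eps w/2\le w-Lw'.
\]
So the path starts with $F\ge Lw'$ and ends with $F\le-Lw'$. Each of its arcs survived Step~2. By (\ref{eq:linear}) and (\ref{eq:tri}), every $f_{AC}$ drops by at most $\eps Lw'$ along such an arc, and hence so does $F$.

Let $x$ be the last vertex of the path with $F(x)\ge Lw'$, and choose $A,C$ with $f_{AC}(x)=F(x)$. Let $y$ be the first vertex after $x$ with $f_{AC}(y)\le-Lw'$. It exists because $f_{AC}\le F$. Every vertex of the segment from $x$ to $y$ satisfies $F\le(1+\eps)Lw'$ and $f_{AC}\ge-(1+\eps)Lw'$. So the segment lies in $X_{AC}$.

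For $\mu=\mu_{AC}$, equations (\ref{eq:child}) and (\ref{eq:linear}) give $g_\mu(y)\ge\tau_{AC}+w'$ and $g_\mu(x)\le\tau_{AC}-w'$. The reversed segment is a path of undeleted $\mu$-arcs from $y$ to $x$ inside $X_{AC}$. This contradicts the induction hypothesis. \qed
\end{proof}

The \emph{load} of a call in scenario $i$ is $\sum c_i(e)q_\nu(e)$, summed over the $\nu$-arcs with both ends in $X$.

\begin{lemma}\label{lem:cost}
Run at most $n$ calls at roots, independently. Suppose their total load is at most $3\lambda$ in every scenario. With probability at least $1-\lambda^{-2}$, no failure is reported and the deleted arcs cost $O(\lambda^{29}\log K)$ in every scenario.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:count}, the expected sum of $|X|$ over the calls of depth $h$ is at most $n^2((1+8\eps)/M)^h\le2\cdot2^{-\lambda}$. So a failure has probability at most $\lambda^{-2}/2$.

Fix a scenario. For a call of depth $k$, let $\beta$ be its load divided by $w_k$. By (\ref{eq:budget}) and (\ref{eq:inv}), $\beta\le2M^2$. Let $\beta'$ be the sum of the corresponding quantities over the calls it makes. By (\ref{eq:child}), an arc is no longer at a child than at its parent. Lemma~\ref{lem:count}, applied to one end of each arc, gives
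\[
\E\beta'\le(1+8\eps)\beta,\qquad 0\le\beta'\le\lambda^2M\beta\le Q:=2\lambda^{20}.
\]
For $0<u\le\eps/Q$, the inequality $e^x\le1+x+x^2$ on $[0,1]$ yields
\[
\E e^{u\beta'}\le1+(1+\eps)u\,\E\beta'\le e^{(1+10\eps)u\beta}.
\]

Let $Y_k$ be the sum of $\beta$ over all calls of depth $k$. Given their arguments, these calls use independent randomness. Hence $\E e^{uY_{k+1}}\le\E e^{(1+10\eps)uY_k}$. Take $u=\eps/(2Q)$ and iterate, using $(1+10\eps)^h\le2$ and $Y_0\le3\lambda M$. For every $k<h$ we get $\E e^{uY_k}\le e^{2uY_0}\le e$. By Markov's inequality and a union bound, with probability at least $1-\lambda^{-2}/2$,
\[
Y_k\le4\lambda^{21}\big(1+\ln(2\lambda^2Kh)\big)
\]
for all scenarios and all $k<h$.

An arc deleted at depth $k$ has length more than $w_k/(\lambda M)$. So these arcs cost at most $\lambda^7Y_k$. Summing over $k<h$, with $h=O(\lambda/\log\lambda)$, completes the proof. \qed
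\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:cut}.}
Use one root, with the side system $g(s)=1$, $g(t)=0$. A cut of cost at most $1$ realizes it. Find a closed forest and call $\Cut$ at the root with $\tau=1/2$ and $X=V$. The load is at most $1$ by (\ref{eq:budget}). Output the set reachable from $s$ after the deletions. Lemmas~\ref{lem:sep} and~\ref{lem:cost} give the claim.

For regret, compute a maximum $s$-$t$ flow $\phi_i$ with capacities $c_i$. On every ordered pair define the residual capacity
\[
c_i'(x,y)=c_i(x,y)-\phi_i(x,y)+\phi_i(y,x)\ge0 .
\]
The net flow across every $s$-$t$ cut $S$ is $\mathrm{opt}_i$, so $c_i'(\delta(S))=c_i(\delta(S))-\mathrm{opt}_i$. Apply the first part to $c'_1,\dots,c'_K$. \qed

\subsection{Growing the Forest}\label{sec:grow}

It remains to prove Theorem~\ref{thm:closed}. Each node receives a \emph{weight} $W_\nu$, equal to $1$ for roots. Put $\omega_\nu=W_\nu/n_\nu^2$. A \emph{term} is a node $\nu$ together with an ordered pair $(x,y)\in U_\nu^2$. Its \emph{value} is $d_\nu(x,y)+w_h$. We maximize the concave function
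\[
\Phi=\sum_\nu\ \omega_\nu\sum_{(x,y)\in U_\nu^2}\ln\frac{d_\nu(x,y)+w_h}{1+w_h}.
\]
Every summand is nonpositive. Nodes and members are never removed.

\medskip\noindent\textbf{Algorithm 2.} Start with the roots alone. In round $a=1,2,\dots$ do the following.
\begin{enumerate}
\item Find a feasible LP solution that maximizes $\Phi$ up to an additive error $1/a^2$. Stop if the LP is infeasible.
\item Record the current value of a term if it has no recorded value, or if the ratio of its current and last recorded values lies outside $[5/7,7/5]$. Each recording is an \emph{event} at its node. Let $\ev(\nu)$ count the events at $\nu$ so far.
\item Consider each node $\nu$ of depth less than $h$ and each level $j$. Let $\ell_j=m_j^2/N_j$. A \emph{$j$-epoch} of $\nu$ is a maximal sequence of rounds in which $\lfloor\ev(\nu)/\ell_j\rfloor$, evaluated after Step~2, is constant. In the first round of a $j$-epoch, choose new landmarks of level $j$. They form a maximal family of disjoint $d_\nu$-balls in $U_\nu$, each centered at a member, of radius $5r_j$, and with at least $m_j/2$ elements.
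\item For each such $\nu$, consider all landmarks $A,C$ with $\lev(A)\le\lev(C)=j$ for which $C$ has a user. Unless it was already created in this $j$-epoch, create a child $\mu_{AC}$ with label $\pi_{AC}$ and weight $W_\nu/N_j^6$. Its capacity is $n_\nu$ if $j=0$ and $3m_{j-1}$ otherwise. Add the users of $C$ to its members. All users are computed before any change is made.
\item Stop if Step~4 changed nothing.
\end{enumerate}

Step~1 reduces to linear programming after replacing the logarithm on $[w_h,2]$ by a concave piecewise linear approximation. The ratio $\ell_{j-1}/\ell_j$ is an integer, so the landmarks of all levels up to $j$ stay fixed during a $j$-epoch.

If a child is created with $j\ge1$, some member is not $(j-1)$-dense, and so $m_{j-1}>1$. Thus all capacities lie in $[1,n]$. When the algorithm stops in Step~5, property (b) holds by construction.

For the next two lemmas fix $\nu$, a level $j$, and a round in a $j$-epoch. Write $m=m_j$ and $r=r_j$. Let $U^0$ and $d^0$ be the members and the distances in the first round of the epoch. A pair of current members is \emph{spoiled} if its term has had an event after that round. Fewer than $m^2/N_j$ pairs are spoiled. An unspoiled pair lies in $U^0\times U^0$. Its values in the rounds of the epoch so far differ by a factor of at most $(7/5)^2<2$. Since $w_h\le r$, its distances $d',d''$ in any two of these rounds satisfy
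\begin{equation}\label{eq:stable}
d'\le2d''+r.
\end{equation}

\begin{lemma}\label{lem:cover}
Property (a) holds after Step~3 of every round.
\end{lemma}
\begin{proof}
Let $x$ be $j$-dense, and let $B$ be the set of members within distance $r$ of $x$. Then $|B|\ge m$, so fewer than half of the pairs in $B^2$ are spoiled. Choose $y\in B$ such that
\[
B'=\{y'\in B:(y,y')\text{ is unspoiled}\}
\]
has at least $m/2$ elements. By (\ref{eq:stable}), $B'$ lies in the $d^0$-ball of radius $5r$ around $y$. By maximality, that ball meets a landmark $A$ of level $j$.

All pairs in $B'\times A$ therefore have $d^0$-distance at most $20r$. The unspoiled ones have current distance at most $41r$. The spoiled ones form at most a $4/N_j$ fraction of $B'\times A$. Their distance is at most $z_\nu\le2w_{k-2}=2M^3w_{k+1}$, so they add at most $8w_{k+1}\le r$ to the average. Hence $d_\nu(B',A)\le42r$ and $d_\nu(x,A)\le43r$. \qed
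\end{proof}

\begin{lemma}\label{lem:cap}
Every node $\mu$ always satisfies $|U_\mu|\le n_\mu$.
\end{lemma}
\begin{proof}
This holds for roots. For $j=0$, a child has the capacity of its parent and a subset of its members. So let $j\ge1$ and let $C$ be a landmark of level $j$. We show that at most $3m_{j-1}$ vertices have been users of $C$ so far in the epoch.

Set aside the members $x$ for which at least half of the pairs in $\{x\}\times C$ are spoiled. Since $|C|\ge m/2$, there are at most $4m/N_j\le m_{j-1}$ of them. Let $Y$ be the set of remaining vertices that have been users of $C$.

In a round when $x\in Y$ was a user, at least half of $C$ was within distance $200r$ of $x$. One of these pairs is unspoiled. By (\ref{eq:stable}), $x$ is within $d^0$-distance $406r$ of the center of $C$. Thus $Y$ has $d^0$-diameter at most $812r$.

Suppose $|Y|\ge2m_{j-1}$. Then fewer than half of the pairs in $Y^2$ are spoiled, so some $x\in Y$ forms unspoiled pairs with at least $m_{j-1}$ vertices of $Y$. In a round when $x$ was a user, these vertices were members within distance $1625r\le r_{j-1}$ of $x$. So $x$ was $(j-1)$-dense, which is impossible for a user of $C$. Hence $|Y|<2m_{j-1}$. \qed
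\end{proof}

It follows that a node has at most $2N_j$ landmarks of level $j$. We next bound the number of events.

\begin{lemma}\label{lem:events}
Let $W$ be the total weight of all nodes after $T\le2^{\lambda^2}$ rounds. Then $\sum_\nu\omega_\nu\ev(\nu)=O(\lambda^7)\,W$.
\end{lemma}
\begin{proof}
Let $\Phi_a^*$ be the optimum in round $a$. By Lemma~\ref{lem:cap},
\[
-W\ln(2/w_h)\le\Phi_a^*\le0,\qquad\text{and}\qquad\ln(2/w_h)=O(\lambda).
\]
Take rounds $a<b$. Restricted to the variables of round $a$, the solution of round $b$ is feasible in round $a$. Its objective value there is at least $\Phi_b^*-1/b^2$, since the omitted summands are nonpositive. The midpoint of the two solutions is also feasible in round $a$.

For a term present in round $a$, let $\Delta_{ab}$ be the logarithm of the ratio of its values in the two rounds. Apply the identity
\[
\ln\frac{x+y}2=\frac{\ln x+\ln y}2+\ln\cosh\frac{\ln x-\ln y}2
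\]
to the midpoint. This gives
\begin{equation}\label{eq:move}
\sum_{\text{terms of round }a}\omega_\nu\ln\cosh\frac{\Delta_{ab}}2\ \le\ \frac{\Phi_a^*-\Phi_b^*}2+\frac1{a^2}.
\end{equation}
Sum (\ref{eq:move}) over all dyadic intervals $[a,b]=[p2^i,(p+1)2^i]\subseteq[1,T]$. For each length the right side telescopes to $O(\lambda W)$. There are at most $\lambda^2$ lengths, so the total is $O(\lambda^3W)$.

Between two consecutive events of a term, the logarithm of its value changes by more than $1/3$. The interval between them splits into at most $2\lambda^2$ dyadic intervals. On one of these $|\Delta_{ab}|\ge1/(6\lambda^2)$, which contributes $\Omega(\omega_\nu\lambda^{-4})$ to the total. Different events of the same term use different intervals. So the events other than the first of each term have total $\omega$-weight $O(\lambda^7W)$. The first events have total $\omega$-weight $\sum_\nu\omega_\nu|U_\nu|^2\le W$. \qed
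\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:closed}.}
By Lemma~\ref{lem:cover}, the forest is closed if the algorithm stops in Step~5. We must bound the running time. Consider the state after any $T\le2^{\lambda^2}$ rounds.

A node $\nu$ has had at most $1+\ev(\nu)N_j^3/n_\nu^2$ epochs of level $j$. Each creates at most $2N_j\cdot3N_j$ children whose landmark $C$ has level $j$. The total weight of the children of $\nu$ is therefore at most
\[
\sum_j\Big(1+\frac{\ev(\nu)N_j^3}{n_\nu^2}\Big)6N_j^2\,\frac{W_\nu}{N_j^6}\ \le\ \frac7{N_0}\big(W_\nu+\omega_\nu\ev(\nu)\big).
\]
Sum over $\nu$ and use Lemma~\ref{lem:events} with $N_0=\lambda^{18}$. We obtain $W\le2n+W/2$, that is, $W\le4n$.

No node has very small weight. Along a path from a root, steps of level $0$ divide the weight by at most $N_0^{6h}=2^{O(\lambda)}$ in total. A step of level $j\ge1$ divides the weight by $N_j^6$. It also divides the capacity by $N_{j-1}/3\ge N_j^{1/(2\kappa)}$. Capacities lie in $[1,n]$, so these steps divide the weight by at most $n^{12\kappa}$ in total. Every weight is thus $2^{-O(\lambda)}$, and there are $2^{O(\lambda)}$ nodes.

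Every round except the last adds a member to some node. Hence $T\le2^{O(\lambda)}$, with an absolute constant in the exponent. This is less than $2^{\lambda^2}$, so the algorithm stops within $2^{O(\lambda)}=n^{O(1)}$ rounds. Each round takes polynomial time. \qed

\section{Min-Max Symmetric Multicut and Correlation Clustering}\label{sec:multi}

We prove Theorem~\ref{thm:multi} by ball carving with geometric radii, in the style of directed low-diameter decompositions \cite{KPRT,BNW}. The boundary of each ball is cut by Algorithm~1.

The side system has auxiliary variables $\rho(x,y)\in[0,1]$ that vanish for $x=y$ and satisfy the directed triangle inequality. We require $\rho(u,v)+\rho(v,u)\ge1$ for each demand pair, and $\sum_{e\in E}c_i(e)\rho(e)\le1$ for each $i$. Every vertex $v$ has two roots $v^+$ and $v^-$, with
\[
g_{v^+}(x)=1-\rho(v,x),\qquad g_{v^-}(x)=\rho(x,v),\qquad q_{v^\pm}(x,y)\le\rho(x,y).
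\]
A solution $Z$ of cost at most $1$ realizes this system. Let $\rho(x,y)$ indicate that $y$ is unreachable from $x$ in $G-Z$. Let $S_{v^+}$ be the set reachable from $v$, and $S_{v^-}$ the set that cannot reach $v$. Only arcs of $Z$ leave these sets.

Find a closed forest. Delete all arcs with $\rho(e)>1/M$, at cost at most $M$ in each scenario. Then run $\lambda$ phases. In a phase, process each strongly connected component $U$ of the current graph as follows. Start with $Y=U$, and repeat these steps while $Y$ contains a demand pair.
\begin{enumerate}
\item Name the pair $u,v$ so that $\rho(u,v)\ge1/2$. The sets $\{x\in Y:\rho(u,x)<1/4\}$ and $\{x\in Y:\rho(x,v)<1/4\}$ are disjoint. If the first has at most $|U|/2$ elements, put $D(x)=\rho(u,x)$. Otherwise put $D(x)=\rho(x,v)$.
\item Draw an integer $p\ge0$ with probability $2^{-p-1}$. Let
\[
I=\{x\in Y:D(x)\le3p/M\},\qquad X=\{x\in Y:D(x)\le3(p+1)/M\}.
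\]
\item In the first case schedule $\Cut(u^+,1-(3p+1)/M,X)$. In the second case schedule $\Cut(v^-,(3p+1)/M,X)$. Remove $I$ from $Y$.
\end{enumerate}
The center of the ball lies in $I$, so a phase schedules at most $n$ calls. They are run independently at the end of the phase.

\begin{lemma}\label{lem:phase}
With probability at least $1-2\lambda^{-2}$, a phase deletes arcs of cost $O(\lambda^{29}\log K)$ in every scenario, and each new strongly connected component that contains a demand pair has at most half the size of the old component containing it.
\end{lemma}
\begin{proof}
Given the past and given that $x\in X$, we have $x\in I$ with probability at least $1/2$. So with probability at least $1-2n8^{-\lambda}$, every vertex lies in at most $3\lambda$ sets $X$ and every $p$ is at most $3\lambda$. Assume this. Then every $X$ has radius less than $1/4$, so $|X|\le|U|/2$. Since $q_{v^\pm}\le\rho$, the calls have total load at most $3\lambda$. Lemma~\ref{lem:cost} bounds the cost and the probability of failure.

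Suppose no failure occurs. Let $H\subseteq U$ be a new component that contains a demand pair. It is not contained in the final set $Y$, so it meets some $I$. For the first such $I$ we have $H\subseteq Y$. We claim that $H$ is contained in the corresponding $X$, which proves the lemma.

Suppose not, and let $D=\rho(u,\cdot)$. Take a path in $H$ from $I$ to a vertex outside $X$, and stop just before it first leaves $X$. Its arcs have $\rho\le1/M$, so it ends at a vertex with $D>(3p+2)/M$. As $w_0=1/M$, this contradicts Lemma~\ref{lem:sep}. If $D=\rho(\cdot,v)$, take a path in $H$ from outside $X$ to $I$, and argue in the same way with its final segment inside $X$. \qed
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:multi}.}
With probability at least $1-2/\lambda$ all phases succeed. A component containing a demand pair would then have at most $n/2^\lambda\le1$ vertices, so there is none. The total cost is $O(\lambda^{30}\log K)$. The following reductions give the other claims. Each works in all scenarios at once.

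\emph{Feedback arc set.} Make every pair of vertices a demand pair.

\emph{2CNF deletion.} Build the implication graph on the literals. A clause $a\vee b$ gives arcs $\neg a\to b$ and $\neg b\to a$, each with the costs of the clause. The demand pairs are $\{x,\neg x\}$. A formula is satisfiable exactly when no such pair is strongly connected \cite{APT}. Deleting the arcs of the violated clauses at most doubles the cost of an assignment. Conversely, given a symmetric multicut, discard the clauses that lost an arc and satisfy the rest.

\emph{Undirected multicut.} Replace each edge by two opposite arcs with its costs. Given a partition, order its parts and delete the backward arcs. This has the same cost. Conversely, an edge between two strongly connected components has lost at least one of its arcs.

\emph{Correlation clustering.} We use the reduction of \cite{DEFI}, as in \cite{AGKSS}. Keep the positive edges. Replace each negative edge $uv$ by a new vertex $a$, an edge $ua$ with the costs of $uv$, and a demand pair $\{a,v\}$. A clustering extends at the same cost: put $a$ with $u$ if $u$ and $v$ are separated, and alone otherwise. Conversely, a multicut that keeps $u$ and $v$ together must cut $ua$. \qed

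\section{Min-Max Boolean Constraint Satisfaction}\label{sec:csp}

We use the following consequence of the classification in \cite{KSTW}. Suppose $\Gamma$ is not $0$-valid, $1$-valid, bijunctive or IHS-B. Then, for one objective, either deciding whether the optimum is zero is NP-hard, or Nearest Codeword or Min Horn Deletion reduces to the problem with a constant loss in the ratio. These two problems are quasi-NP-hard to approximate within $2^{\log^{1-\epsilon}n}$. The 2-monotone and width-2 affine classes, listed separately in \cite{KSTW}, are bijunctive. This is the negative half of Theorem~\ref{thm:csp}.

\medskip\noindent\emph{Proof of the positive half of Theorem~\ref{thm:csp}.}
If $\Gamma$ is $0$-valid or $1$-valid, a constant assignment has cost zero. Otherwise replace each constraint by its $O_\Gamma(1)$ clauses, each carrying the costs of the constraint. This changes the cost of any assignment by a factor $O_\Gamma(1)$ in every scenario. The bijunctive case now follows from Theorem~\ref{thm:multi}.

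Let $\Gamma$ be IHS-B, with positive clauses of width at most $b$. Enlarge $\lambda_0$, if necessary, so that $M\ge4b$. Form a digraph on the variables and a new vertex $t$. A clause $\neg x\vee y$ gives an arc $(x,y)$, and a clause $\neg x$ gives an arc $(x,t)$. Use one root. The side system has $g(t)=0$ and a variable $y_P\ge0$ for each positive clause $P$, with
\[
y_P+\sum_{x\in P}g(x)\ge1\quad\text{for all }P,\qquad\qquad\sum_Pc_i(P)\,y_P\le1\quad\text{for all }i.
\]
The set of true variables in an assignment of cost at most $1$ realizes this system.

Find a closed forest and call $\Cut$ at the root, with $\tau=1/M$ and with all vertices as $X$. Let $S$ be the set reachable from $\{x:g(x)\ge2/M\}$ after the deletions. If no failure is reported, Lemma~\ref{lem:sep} gives $t\notin S$. Make exactly the variables in $S$ true.

Every violated clause that is represented by an arc has been deleted. By Lemma~\ref{lem:cost}, these clauses cost $O(\lambda^{29}\log K)$ in each scenario, with probability at least $1-\lambda^{-2}$. A violated positive clause $P$ has $g(x)<2/M$ for all its variables, so $y_P\ge1/2$. Such clauses cost at most $2$ in each scenario. \qed

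\begin{thebibliography}{99}

\bibitem{AGKSS} S.~Ahmadi, S.~Galhotra, S.~Khuller, B.~Saha, R.~Schwartz. Min-max correlation clustering via MultiCut. arXiv, 2019. Preliminary version in IPCO 2019.

\bibitem{ABV08} H.~Aissi, C.~Bazgan, D.~Vanderpooten. Complexity of the min-max (regret) versions of min cut problems. \emph{Discrete Optimization} 5, 2008.

\bibitem{ABV09} H.~Aissi, C.~Bazgan, D.~Vanderpooten. Min-max and min-max regret versions of combinatorial optimization problems: a survey. \emph{European J. Oper. Res.} 197, 2009.

\bibitem{APT} B.~Aspvall, M.~Plass, R.~Tarjan. A linear-time algorithm for testing the truth of certain quantified Boolean formulas. \emph{Inf. Process. Lett.} 8, 1979.

\bibitem{BLR} \'E.~Bamas, S.~Li, L.~Rohwedder. Randomized rounding over dynamic programs. arXiv:2511.03490, 2025.

\bibitem{BBC} N.~Bansal, A.~Blum, S.~Chawla. Correlation clustering. \emph{Machine Learning} 56, 2004.

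\bibitem{BNW} A.~Bernstein, D.~Nanongkai, C.~Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. FOCS 2022.

\bibitem{CGS} M.~Charikar, N.~Gupta, R.~Schwartz. Local guarantees in graph cuts and clustering. IPCO 2017.

\bibitem{DEFI} E.~Demaine, D.~Emanuel, A.~Fiat, N.~Immorlica. Correlation clustering in general weighted graphs. \emph{Theor. Comput. Sci.} 361, 2006.

\bibitem{KMZ} S.~Kalhan, K.~Makarychev, T.~Zhou. Correlation clustering with local objectives. NeurIPS 2019.

\bibitem{KZ} A.~Kasperski, P.~Zieli\'nski. On the approximability of minmax (regret) network optimization problems. \emph{Inf. Process. Lett.} 109, 2009.

\bibitem{KSTW} S.~Khanna, M.~Sudan, L.~Trevisan, D.~Williamson. The approximability of constraint satisfaction problems. \emph{SIAM J. Comput.} 30, 2001.

\bibitem{KPRT} P.~Klein, S.~Plotkin, S.~Rao, \'E.~Tardos. Approximation algorithms for Steiner and directed multicuts. \emph{J. Algorithms} 22, 1997.

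\bibitem{LV} Y.~T.~Lee, S.~Vempala. Tutorial on the robust interior point method. arXiv, 2021.

\bibitem{LXZ} S.~Li, C.~Xu, R.~Zhang. Polylogarithmic approximation for robust $s$-$t$ path. ICALP 2024. arXiv:2305.16439.

\bibitem{LS} L.~Lov\'asz, A.~Schrijver. Cones of matrices and set-functions and 0-1 optimization. \emph{SIAM J. Optim.} 1, 1991.

\bibitem{McShane} E.~J.~McShane. Extension of range of functions. \emph{Bull. Amer. Math. Soc.} 40, 1934.

\bibitem{MPVX} G.~Miller, R.~Peng, A.~Vladu, S.~C.~Xu. Improved parallel algorithms for spanners and hopsets. SPAA 2015.

\bibitem{MPX} G.~Miller, R.~Peng, S.~C.~Xu. Parallel graph decompositions using random shifts. SPAA 2013.

\bibitem{MABT} A.~Miyauchi, F.~Adriaens, F.~Bonchi, N.~Tatti. Multilayer correlation clustering. AISTATS 2026. arXiv:2404.16676.

\bibitem{PM} G.~Puleo, O.~Milenkovic. Correlation clustering and biclustering with locally bounded errors. ICML 2016.

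\bibitem{Seymour} P.~Seymour. Packing directed circuits fractionally. \emph{Combinatorica} 15, 1995.

\bibitem{TV} M.~Taziki, A.~Vakilian. Approximation algorithms for multi-criteria network design problems. arXiv:2611.04742, 2026.

\end{thebibliography}
\end{document}
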